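# Noncommutative maximal inequalities in $L_1$ and Fatou's theorem for free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak type $(1,1)$ maximal inequality for every symmetric Markov semigroup on a semifinite von Neumann algebra which is analytic on $L_1$ and satisfies a gradient estimate. This gives the endpoint $p=1$ of the Junge–Xu maximal theorem for the Poisson semigroups of free groups and tracial free products, and for the $q$-Ornstein–Uhlenbeck semigroups with $|q|<1$. For free groups we obtain Fatou's theorem, the pointwise Riesz summability of order $\delta>1$ of every Fourier series in $L_1$, and the weak type $(1,1)$ of radial multipliers under Hörmander's condition of order $s>3/2$. Neither index can be lowered. The main tool is a Calderón–Zygmund decomposition which requires neither a filtration of subalgebras nor positivity.

**Plan:**

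0. Introduction
1. Preliminaries
2. A decomposition theorem
3. Maximal inequalities
4. Spectral multipliers
5. Individual convergence theorems
6. Examples

## 0. Introduction

The classical theorems on pointwise summation of Fourier series are theorems about $L_1$. Fatou proved that the Poisson integral of a measure on the circle has radial limits almost everywhere, and Lebesgue proved the almost everywhere convergence of the Fejér means of an integrable function. Both results reflect a maximal inequality of weak type $(1,1)$.

In von Neumann algebras, inequalities of this type go back to Cuculescu [Cu] for martingales and to Yeadon [Y] for ergodic averages. Junge and Xu [JX] developed the corresponding $L_p$ theory. They also proved Stein's maximal inequality, in which the averages of a symmetric semigroup are replaced by the semigroup itself. Their featured application [JX, Theorem 0.3] concerns the Poisson semigroup $\lambda(g)\mapsto e^{-t|g|}\lambda(g)$ of a free group, and gives the radial maximal inequality and radial convergence for $p>1$. The theory for $p>1$ has since grown considerably. Hong, Wang and Wang [HWW] treated summation methods for Fourier series on discrete groups, and [GHR, HLRW] contain recent advances on ergodic averages.

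The case $p=1$ of the free group theorem has, to our knowledge, remained open. Symmetry alone cannot be expected to give it, since Stein's theorem on iterates fails in commutative $L_1$ [Or]. Yeadon's inequality covers subordinated semigroups [JX, Remark 4.7], but on a nonabelian free group no power $|g|^\alpha$ with $\alpha>1$ is conditionally negative definite. The weak type estimates for operator-valued functions [Me, P, CCP, HWWX], and those transferred from them to quantum tori [CXY], ultimately apply Cuculescu's construction to dyadic martingales. No comparable filtration is available in a free group factor. For the same reason, the endpoint theory of multipliers on such algebras has mostly been carried out in BMO [JMP, JMPX, FMS].

In this paper we show that the subalgebras can be dispensed with. A stopping time construction is possible for any sequence of bounded maps, provided that each map is approximately a module map over the ranges of the preceding ones.

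Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $(T_t)_{t\ge0}$ be a w\*-continuous semigroup of normal maps on $\mathcal M$. We consider the following conditions.

* **(0.I)** Each $T_t$ is unital and completely positive.
* **(0.II)** Each $T_t$ preserves $\tau$, and $\tau(T_t(x)y)=\tau(xT_t(y))$ for $x\in L_1(\mathcal M)\cap\mathcal M$, $y\in\mathcal M$.
* **(0.III)** $\big\|T_s(|T_ty|^2)-|T_{s+t}y|^2\big\|_\infty\le K\,\dfrac st\,\|y\|_\infty^2$ for $y\in\mathcal M$ and $s,t>0$.
* **(0.IV)** $(T_t)$ is a bounded analytic semigroup on $L_1(\mathcal M)$, that is, $\sup_t\|t\,\partial_tT_t\|_{L_1\to L_1}<\infty$.
* **(0.V)** $(T_t)$ extends holomorphically to $\operatorname{Re}z>0$, with $\|T_z\|_{L_1\to L_1}\le K(|z|/\operatorname{Re}z)^\kappa$ for some $\kappa\ge0$.

Condition (0.III) follows from the Bakry–Émery condition $\Gamma_2\ge0$, and holds for every symmetric Markov semigroup of Fourier multipliers on a discrete group. Clearly (0.V) implies (0.IV). We write $T_t=e^{-tA}$ on $L_2(\mathcal M)$.

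**Theorem 0.1.** *Assume* (0.I)–(0.IV). *For every $x\in L_1(\mathcal M)$ and $\lambda>0$ there is a projection $e\in\mathcal M$ such that*
$$\tau(e^\perp)\le C\,\frac{\|x\|_1}{\lambda}\qquad\text{and}\qquad\sup_{t>0}\|e\,T_t(x)\,e\|_\infty\le\lambda .$$
*The constant depends only on those in* (0.III) *and* (0.IV). *Moreover, $T_t(x)\to x$ bilaterally almost uniformly as $t\to0$.*

The method also applies to maps which are not positive, including singular integrals. Fix a nonzero $\eta\in C_c^\infty(0,\infty)$ and put
$$\|m\|_{\mathcal H^s}=|m(0)|+\sup_{t>0}\|\eta\,m(t\,\cdot)\|_{H^s(\mathbb R)} .$$
Different choices of $\eta$ give equivalent norms.

**Theorem 0.2.** *Assume* (0.I)–(0.III) *and* (0.V).

i) *If $\delta>\kappa$, the Riesz means $B_R^\delta=(1-A/R)_+^\delta$, $R\ge1$, satisfy the maximal inequality of Theorem 0.1. For every $x\in L_1(\mathcal M)$, $B_R^\delta(x)\to x$ bilaterally almost uniformly as $R\to\infty$.*

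ii) *If $s>\kappa+\frac12$ and $\|m\|_{\mathcal H^s}<\infty$, then $m(A)$ is bounded from $L_1(\mathcal M)$ to $L_{1,\infty}(\mathcal M)$, and on $L_p(\mathcal M)$ for $1<p<\infty$.*

The hypotheses hold with $\kappa=1$ for groups acting on real trees, for tracial free products, and for the $q$-Gaussian algebras with $|q|<1$. For free groups the conclusions read as follows.

**Theorem 0.3.** *Let $\mathbb F_n$ be the free group on $n\le\infty$ generators and let $T_t\lambda(g)=e^{-t|g|}\lambda(g)$.*

i) *The conclusions of Theorem 0.1 hold, and those of Theorem 0.2 hold for $\delta>1$ and $s>3/2$. The constants do not depend on $n$.*

ii) *For every bounded functional $\mu$ on $C_r^*(\mathbb F_n)$, the Poisson integral*
$$T_t\mu=\sum_g e^{-t|g|}\,\mu(\lambda(g)^*)\,\lambda(g)$$
*converges bilaterally almost uniformly, as $t\to0$, to the density of the normal part of $\mu$.*

iii) *If $n\ge2$, the weak type inequalities of Theorem 0.2 fail for $\delta<1$ and for $s<3/2$.*

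The mean theory underlying i) is known. The bound (0.V) for free groups goes back to Pytlik and Szwarc [PS], and Mei and de la Salle [MS] studied the complete boundedness of smooth radial multipliers and the $H^\infty$-calculus on $L_p$. What is added here are the weak type and pointwise statements.

Our last result involves no semigroup. Pointwise summation methods in $L_p$, $p>1$, were constructed in [HWW] for amenable groups and for a class of weakly amenable groups with the Haagerup property.

**Theorem 0.4.** *Let $G$ be a countable group which is weakly amenable with constant $1$. There is a sequence $(S_j)$ of finitely supported Fourier multipliers which satisfies the weak type $(1,1)$ maximal inequality, and such that $S_j(x)\to x$ bilaterally almost uniformly for every $x\in L_1(VN(G))$.*

Let us explain the main idea. As in the covering method of Córdoba and Fefferman [CF], we select the regions where the averages of $x$ are large and control the overlap of their images under the adjoint maps. The overlap is recorded by an increasing sequence of positive operators $Z_j$. Spectral projections of an increasing sequence need not increase. Cuculescu's remedy, compression by the previous projection, would destroy the regularity that we need in place of measurability. We therefore compress by a smooth function of $Z_j$, and add a drift which moves the spectrum across the region where this function is neither $0$ nor $1$. The resulting projections are exactly nested and are separated from one another by regular cutoffs. The use of a semigroup in place of averages over cubes is in the spirit of Duong and McIntosh [DM].

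Section 1 collects elementary facts. Section 2 contains the decomposition theorem. The maximal inequalities are derived from it in section 3 and the multiplier theorem in section 4. Section 5 deals with pointwise convergence and proves Theorem 0.4. In section 6 we verify the hypotheses in the examples and prove Theorem 0.3. We do not treat the non tracial case, the cases $q=\pm1$, or the critical indices $\delta=1$ and $s=3/2$.

## 1. Preliminaries

We write $L_p=L_p(\mathcal M,\tau)$ and refer to [FK] for measurable operators. The quasi-norm of $L_{1,\infty}$ is $\sup_{\lambda>0}\lambda\,\tau(\mathbf 1_{(\lambda,\infty)}(|x|))$.

A family $(\Phi_i)$ of linear maps on $L_1$ is of *weak type $(1,1)$* with constant $C$ if for all $x\in L_1$ and $\lambda>0$ there is a projection $e$ with
$$\tau(e^\perp)\le C\|x\|_1/\lambda,\qquad \sup_i\|e\,\Phi_i(x)\,e\|_\infty\le\lambda .$$
Up to a change of constant, it suffices to check this for selfadjoint $x$, or for positive $x$. A net $(x_i)$ converges to $x$ *bilaterally almost uniformly* (b.a.u.) if for every $\varepsilon>0$ there is a projection $e$ with $\tau(e^\perp)<\varepsilon$ and $\|e(x_i-x)e\|_\infty\to0$.

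We call a linear map $\Phi$ on $L_1+\mathcal M$ *admissible* if it is bounded on $L_1$ and on $\mathcal M$, and
$$\tau(\Phi(x)y)=\tau(x\Phi(y)),\qquad x\in L_1,\ y\in\mathcal M .$$
Its norms on $L_1$ and on $\mathcal M$ are then equal, and are denoted by $\|\Phi\|$. For $a\in\mathcal M$ put
$$D_\Phi(a)=\sup_{\|y\|_\infty\le1}\max\big\{\|\Phi(ay)-a\Phi(y)\|_\infty,\ \|\Phi(ya)-\Phi(y)a\|_\infty\big\}.$$
This is a seminorm in $a$ and in $\Phi$. Moreover,
$$D_\Phi(1)=0,\qquad D_\Phi(a)\le2\|\Phi\|\,\|a\|_\infty,\qquad D_\Phi(ab)\le D_\Phi(a)\|b\|_\infty+\|a\|_\infty D_\Phi(b).\tag{1.1}$$

**Lemma 1.1.** *Let $a\in\mathcal M$ be selfadjoint.*

i) *If $f\in C_c^\infty(\mathbb R)$, then $D_\Phi(f(a))\le c_fD_\Phi(a)$, where $c_f$ depends only on $f$.*

ii) *If $\|a\|_\infty\le1$, then $D_\Phi(|a|)\le4\|\Phi\|^{1/2}D_\Phi(a)^{1/2}$.*

*Proof.* By (1.1), $D_\Phi(e^{iua})\le D_\Phi\big(n(e^{iua/n}-1)\big)$ for every $n\ge1$. Hence $D_\Phi(e^{iua})\le|u|D_\Phi(a)$, and Fourier inversion gives i). For ii) use
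$$|a|=\frac\pi2-\frac4\pi\sum_{n\ \mathrm{odd}}\frac{\cos na}{n^2}$$
and the estimate $D_\Phi(\cos na)\le\min\{2\|\Phi\|,nD_\Phi(a)\}\le(2n\|\Phi\|D_\Phi(a))^{1/2}$. $\square$

**Lemma 1.2.** *Let $(x_i)_{i\in I}\subset L_1^+$, where $I$ is the union of an increasing sequence of sets $I_n$. Suppose there are projections $e_n$ with $\tau(e_n^\perp)\le\alpha$ and $e_nx_ie_n\le\lambda$ for $i\in I_n$. Then there is a projection $e$ with $\tau(e^\perp)\le2\alpha$ and $ex_ie\le4\lambda$ for all $i\in I$.*

*Proof.* Let $h$ be a w\*-cluster point of $(e_n)$. Then $0\le h\le1$ and $\tau(1-h)\le\alpha$. The set $\{y\in L_2:\|y\|_\infty\le\sqrt\lambda\}$ is weakly closed, so $\|x_i^{1/2}h\|_\infty\le\sqrt\lambda$ for every $i$. Take $e=\mathbf 1_{[1/2,1]}(h)$. Then $e^\perp\le2(1-h)$, and $e=hk$ with $\|k\|_\infty\le2$. $\square$

## 2. A decomposition theorem

Fix functions $\chi,\varphi,\psi\in C_c^\infty(\mathbb R)$ with values in $[0,1]$ such that

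* $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,6]$;
* $\varphi=1$ on $[2,4]$ and $\varphi=0$ on $[0,1]\cup[5,6]$;
* $\psi=0$ on $[0,3]$ and $\psi=1$ on $[4,6]$.

With the constants of Lemma 1.1, define the absolute constant
$$\sigma=\min\big\{2^{-10},\ (5+c_\varphi+2c_\chi)^{-1}\big\}.$$

**Definition 2.1.** Let $(S_j)_{j\ge0}$ be admissible maps which preserve selfadjointness. For an admissible $\Phi$, let $\|\Phi\|_{(j)}$ be the least $N$ such that
$$\|\Phi\|\le N\qquad\text{and}\qquad D_\Phi(S_iy)\le N\sigma^{2(j-i)}\|y\|_\infty\quad(0\le i<j,\ y\in\mathcal M).$$
We say that $(S_j)$ is an *approximate filtration* with constant $K\ge1$ if $\|S_j\|_{(j)}\le K$ for all $j$.

An increasing sequence of trace preserving conditional expectations is an example. In that case $D_{S_j}(S_iy)=0$ for $i<j$.

To projections $0=p_0\le p_1\le\cdots$ with supremum $p$ we associate the invertible positive contractions
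$$w_j=p_j^\perp+\sum_{i<j}2^{\,i-j}(p_{i+1}-p_i).$$
Summing geometric series, we find
$$\sum_jw_jp_j=p,\qquad\sum_jw_j^{1/2}p_j\le3p.\tag{2.1}$$

**Theorem 2.2.** *Let $(S_j)$ be an approximate filtration with constant $K$. Let $x\in L_1$ be selfadjoint and $\lambda>0$. There are projections $0=p_0\le p_1\le\cdots$ with the following properties, where $C$ is an absolute constant.*

i) *$\tau(p)\le CK\|x\|_1/\lambda$.*

ii) *Let $g_j$ and $b_j$ be the spectral parts of $w_jS_j(x)w_j$ corresponding to $[-\lambda,\lambda]$ and to its complement. Then*
$$w_jS_j(x)w_j=g_j+b_j,\qquad\|g_j\|_\infty\le\lambda,\qquad\sum_j\|b_j\|_1\le CK\|x\|_1 .$$

iii) *For every admissible $\Phi$ and every $j$,*
$$\|p^\perp\Phi(y)p^\perp\|_\infty\le C\|\Phi\|_{(j)}\|w_jyw_j\|_\infty,\qquad y\in\mathcal M,$$
$$\|p^\perp\Phi(y)p^\perp\|_1\le C\|\Phi\|_{(j)}\|w_j^2yw_j^2\|_1,\qquad y\in L_1 .$$

The rest of this section is the proof. We define operators $Z_j\in L_1^+\cap\mathcal M$ recursively, starting from $Z_0=0$. Given $Z_0,\dots,Z_j$, put
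$$p_j=\mathbf 1_{[3,\infty)}(Z_j).$$
Lemma 2.3 shows inductively that these projections increase, so $w_j$, $g_j$ and $b_j$ are determined. Let $v_j=\operatorname{sgn}(b_j)$, with $\operatorname{sgn}0=0$, and set
$$y_j=K^{-1}S_j(w_jv_jw_j),\qquad Z_{j+1}=Z_j+\varphi(Z_j)+\chi(Z_j)\,|y_j|\,\chi(Z_j).\tag{2.2}$$
The operator $y_j$ is a selfadjoint contraction, and
$$\|y_j\|_1\le\|v_j\|_1\le\|b_j\|_1/\lambda,\qquad\|b_j\|_1=\tau\big(v_jw_jS_j(x)w_j\big)=K\tau(xy_j).\tag{2.3}$$
Since $\varphi(Z_j)\le Z_j$, we have $Z_{j+1}\in L_1^+\cap\mathcal M$.

**Lemma 2.3.** *We have $0\le Z_j\le6$ and $p_j\le p_{j+1}$. The operators $a_j=\psi(Z_j)$ satisfy*
$$a_jp_{j-1}=p_{j-1},\qquad a_jp_j^\perp=0\qquad(j\ge1).\tag{2.4}$$
*Moreover,*
$$\sum_jp_j^\perp|y_j|p_j^\perp\le12,\qquad\tau(p)\le\sum_j\|y_j\|_1 .\tag{2.5}$$

*Proof.* Suppose $0\le Z_j\le6$. Since $\chi(Z_j)p_j=0$, the projection $p_j$ commutes with $Z_{j+1}$, and $Z_{j+1}p_j=(Z_j+\varphi(Z_j))p_j$. The function $u+\varphi(u)$ maps $[3,6]$ into $[4,6]$. Therefore
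$$4p_j\le Z_{j+1}p_j\le6p_j,\qquad0\le Z_{j+1}p_j^\perp\le5p_j^\perp .$$
This gives $0\le Z_{j+1}\le6$ and $p_j\le\mathbf 1_{[4,6]}(Z_{j+1})\le p_{j+1}$, and (2.4) follows.

Write $p_j^\perp=\chi(Z_j)+r$. Then $r$ is a function of $Z_j$ with $0\le r\le\mathbf 1_{(2,3)}(Z_j)$, so $r|y_j|r\le r^2\le\varphi(Z_j)$. Hence
$$p_j^\perp|y_j|p_j^\perp\le2\chi(Z_j)|y_j|\chi(Z_j)+2r|y_j|r\le2(Z_{j+1}-Z_j).$$
Summing over $j$ gives the first inequality in (2.5).

Finally let $h(u)=\min(u,1)=u-(u-1)_+$. For $a,b\in L_1^+$ we have $\tau((a+b-1)_+)\ge\tau((a-1)_+)$, and so $\tau(h(a+b))\le\tau(h(a))+\tau(b)$. Also $h(u+\varphi(u))=h(u)$ on $[0,6]$. Thus
$$\tau(h(Z_{j+1}))\le\tau(h(Z_j))+\|y_j\|_1 .$$
Since $p_j\le h(Z_j)$, the second inequality in (2.5) follows. $\square$

The next lemma plays the role of the off-diagonal decay of a kernel.

**Lemma 2.4.** *Let $m,n\in[-2,3]$ with $n-m\ge\frac12$. For every admissible $\Phi$, every $j$ and every $y\in\mathcal M$,*
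$$\big\|w_j^{-m}\,\Phi(w_j^nyw_j^n)\,w_j^{-m}\big\|_\infty\le C\|\Phi\|_{(j)}\|y\|_\infty .$$

*Proof.* Fix $j$ and let $N=\|\Phi\|_{(j)}$. For $i<j$ we have $D_\Phi(y_i)\le N\sigma^{2(j-i)}$. Lemma 1.1 ii) gives $D_\Phi(|y_i|)\le4N\sigma^{j-i}$. By (2.2), (1.1) and Lemma 1.1 i),
$$D_\Phi(Z_{i+1})\le(1+c_\varphi+2c_\chi)D_\Phi(Z_i)+4N\sigma^{j-i}.$$
By induction and the choice of $\sigma$, $D_\Phi(Z_i)\le N\sigma^{j-i}$ for $i\le j$. Consequently
$$D_\Phi(a_i)\le c_\psi N\,2^{-10(j-i)},\qquad i\le j.\tag{2.6}$$

Put $e_0=p_j^\perp$ and $e_k=p_{j-k+1}-p_{j-k}$ for $1\le k\le j$. These projections have sum $1$, and $w_j=\sum_k2^{-k}e_k$. Suppose $k\ge l+2$ and let $a=a_{j-k+2}$. By (2.4), $ae_k=e_k$ and $ae_l=0$. Hence for $y\in\mathcal M$
$$e_k\Phi(e_ly)=e_k\big(a\Phi(e_ly)-\Phi(ae_ly)\big),\qquad e_l\Phi(e_ky)=e_l\big(\Phi(ae_ky)-a\Phi(e_ky)\big).$$
Let $\gamma_{kl}=1$ if $|k-l|\le1$, and $\gamma_{kl}=2^{-5\max(k,l)}$ otherwise. By (2.6),
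$$\|e_k\Phi(e_ly)\|_\infty\le CN\gamma_{kl}^2\|y\|_\infty\qquad\text{for all }k,l .$$
The same estimate holds with the projections on the right. Taking the geometric mean of the two, we get
$$\|e_k\Phi(e_lye_{l'})e_{k'}\|_\infty\le CN\gamma_{kl}\gamma_{k'l'}\|y\|_\infty .$$
The norm in the statement is therefore at most
$$CN\Big(\sum_{k,l\ge0}2^{mk-nl}\gamma_{kl}\Big)^2\|y\|_\infty .$$
The terms with $|k-l|\le1$ are summable because $n-m\ge\frac12$. The others are summable because $mk-nl\le3\max(k,l)$. $\square$

*Proof of Theorem 2.2.* Lemma 2.4 with $\Phi=K^{-1}S_j$ and $(m,n)=(\frac12,1)$ shows that $y_j=w_j^{1/2}u_jw_j^{1/2}$ with $\|u_j\|_\infty\le C$. Hence $y_j^2\le C^2w_j$. Since the square root is operator monotone, $|y_j|\le Cw_j^{1/2}$. By (2.5) and (2.1),
$$\sum_j|y_j|\le2\sum_jp_j^\perp|y_j|p_j^\perp+2\sum_jp_j|y_j|p_j\le24+6C .$$
As $-|y_j|\le y_j\le|y_j|$, the partial sums of $\sum_jy_j$ are bounded in $\mathcal M$ by the same constant. The second formula in (2.3) now gives ii). The first formula in (2.3) and (2.5) then give i).

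For iii), note that $p^\perp w_j=p^\perp$. The first inequality follows from the case $(m,n)=(-2,-1)$ of Lemma 2.4. For $y\in L_1$ and $y'\in p^\perp\mathcal Mp^\perp$ we have
$$\tau(\Phi(y)y')=\tau\Big(w_j^2yw_j^2\cdot w_j^{-2}\Phi(w_j^3y'w_j^3)w_j^{-2}\Big).$$
So the second inequality follows from the case $(m,n)=(2,3)$. $\square$

## 3. Maximal inequalities

We begin with a general consequence of Theorem 2.2.

**Theorem 3.1.** *Let $(S_j)$ be an approximate filtration with constant $K$. Let $\omega$ be a positive Borel measure on a curve or an interval $\Omega$. For each $j$ let $(\Phi_{j,u})_{u\in\Omega}$ be a norm continuous family of admissible maps, and assume that*
$$\sup_j\int_\Omega\|\Phi_{j,u}\|_{(j)}\,d\omega(u)\le N .$$
*Then the family of all maps*
$$\int_\Omega c(u)\,\Phi_{j,u}S_j\,d\omega(u),\qquad j\ge0,\quad c\text{ Borel},\ |c|\le1,$$
*is of weak type $(1,1)$ with constant $CKN$. In particular, $(S_j)$ is of weak type $(1,1)$.*

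*Proof.* Apply Theorem 2.2 to a selfadjoint $x\in L_1$ and $\lambda>0$. Then
$$p^\perp\Phi_{j,u}(S_jx)p^\perp=G_{j,u}+B_{j,u},$$
where
$$G_{j,u}=p^\perp\Phi_{j,u}(w_j^{-1}g_jw_j^{-1})p^\perp,\qquad B_{j,u}=p^\perp\Phi_{j,u}(w_j^{-1}b_jw_j^{-1})p^\perp .$$
By Theorem 2.2 iii),
$$\|G_{j,u}\|_\infty\le C\lambda\|\Phi_{j,u}\|_{(j)},\qquad\|B_{j,u}\|_1\le C\|b_j\|_1\|\Phi_{j,u}\|_{(j)} .$$
Thus
$$h=\sum_j\int_\Omega\big(|\operatorname{Re}B_{j,u}|+|\operatorname{Im}B_{j,u}|\big)\,d\omega(u)$$
satisfies $h=p^\perp hp^\perp$ and $\|h\|_1\le CKN\|x\|_1$. For all $j$ and $c$, the real and imaginary parts of $\int c(u)B_{j,u}\,d\omega(u)$ lie between $-h$ and $h$.

Put $e=p^\perp\mathbf 1_{[0,N\lambda]}(h)$. Then $\tau(e^\perp)\le CK\|x\|_1/\lambda$, and
$$\Big\|e\int_\Omega c(u)\,\Phi_{j,u}(S_jx)\,d\omega(u)\,e\Big\|_\infty\le CN\lambda$$
for all $j$ and $c$. It remains to rescale $\lambda$. For the last assertion take $\Phi_{j,u}=\mathrm{id}$. $\square$

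We now assume (0.I)–(0.IV). From here on, constants may depend on those in the hypotheses. For $\beta\ge0$ put
$$\Sigma_\beta=\{z:\operatorname{Re}z>0,\ |\operatorname{Im}z|\le\beta\operatorname{Re}z\},\qquad N_\beta=\sup_{z\in\Sigma_\beta}\|T_z\| .$$
We only use those $\beta$ for which $\Sigma_{2\beta}$ lies in an open sector where $T_z$ is bounded and holomorphic. This includes all small $\beta$, and under (0.V) it includes all $\beta$. On such a sector the maps $T_z$ are admissible. We shall also use the resolvents
$$R_t=(1+tA)^{-1}=\int_0^\infty e^{-v}\,T_{vt}\,dv ,$$
which are admissible, unital, completely positive and trace preserving.

**Lemma 3.2.** *Let $z\in\Sigma_\beta$, $t>0$ and $\|a_0\|_\infty\le1$. If $a=T_ta_0$ or $a=R_ta_0$, then*
$$D_{T_z}(a)\le C(1+\beta)\,N_{2\beta}^2\,\Big(\frac{\operatorname{Re}z}{t}\Big)^{1/2}.$$

*Proof.* The second case follows from the first by integration, so let $a=T_ta_0$. By (1.1) we may assume $\operatorname{Re}z\le t$.

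Put $V_s(b)=T_s(|b|^2)-|T_sb|^2$. The Stinespring representation of $T_s$ gives
$$\|T_s(ab)-T_s(a)T_s(b)\|_\infty\le\|V_s(a^*)\|_\infty^{1/2}\,\|V_s(b)\|_\infty^{1/2}.$$
Let $b=T_wy$, where $w\in\Sigma_\beta$ and $\|y\|_\infty\le1$. With $r=\frac12\operatorname{Re}w$ we have $b=T_r(T_{w-r}y)$ and $w-r\in\Sigma_{2\beta}$. So (0.III) applies to both factors on the right. By (0.IV), $\|T_sa-a\|_\infty\le Cs/t$. Altogether,
$$\|T_s(ab)-aT_s(b)\|_\infty\le CN_{2\beta}\,s\,\big((t\operatorname{Re}w)^{-1/2}+t^{-1}\big).\tag{3.1}$$

Let $\|x\|_1\le1$ and
$$F(w)=\tau\big(T_{z-w}(x)\,a\,T_w(y)\big).$$
This function is continuous on the segment $[0,z]$ and holomorphic near the open segment. For $w$ in the open segment and small $s>0$,
$$F(w)-F(w+s)=\tau\Big(T_{z-w-s}(x)\,\big[T_s(ab)-aT_s(b)\big]\Big).$$
Since $\operatorname{Re}w\le t$, (3.1) gives $|F'(w)|\le CN_{2\beta}^2(t\operatorname{Re}w)^{-1/2}$. The segment has length at most $(1+\beta)\operatorname{Re}z$. Integrating along it, we obtain
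$$\big|\tau\big(x\,[T_z(ay)-aT_z(y)]\big)\big|=|F(0)-F(z)|\le C(1+\beta)N_{2\beta}^2\,(\operatorname{Re}z/t)^{1/2}.$$
Multiplication by $a$ on the right is treated in the same way. $\square$

Let $t_0>0$ and $0<\rho\le\sigma^4$, and put
$$t_j=\rho^jt_0,\qquad S_j=R_{t_j}.\tag{3.2}$$
Lemma 3.2 with $\beta=0$ gives, after integration,
$$D_{S_j}(S_iy)\le C\rho^{(j-i)/2}\|y\|_\infty .$$
Thus $(S_j)$ is an approximate filtration, with a constant independent of $t_0$.

*Proof of the maximal inequality in Theorem 0.1.* Take $\rho=\sigma^4$ and a small $\beta>0$. Fix a closed contour $\Omega$ in $\Sigma_\beta$ surrounding $[\rho,1]$. By Lemma 3.2, $\|T_{t_ju}\|_{(j)}\le C$ for all $j$ and all $u\in\Omega$. If $t=rt_j$ with $r\in[\rho,1]$, Cauchy's formula gives
$$T_t=(T_t-t_j\partial_tT_t)S_j=\frac1{2\pi i}\int_\Omega\Big(\frac1{u-r}-\frac1{(u-r)^2}\Big)\,T_{t_ju}S_j\,du .$$
The scalar factor is bounded uniformly in $r$ and $u$. By Theorem 3.1, $(T_t)_{0<t\le t_0}$ is of weak type $(1,1)$ with a constant independent of $t_0$. For positive $x$, Lemma 1.2 allows us to let $t_0\to\infty$. $\square$

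Assume now (0.V) as well. Let $f$ be a compactly supported continuous function on $\mathbb R$, and suppose that
$$e^\xi f(\xi)=\int_{\mathbb R}c(u)e^{iu\xi}\,du,\qquad\int_{\mathbb R}|c(u)|(1+|u|)^\kappa\,du<\infty .$$
Then $f(tA)$ extends to the admissible map
$$f(tA)=\int_{\mathbb R}c(u)\,T_{t(1-iu)}\,du.\tag{3.3}$$

**Lemma 3.3.** *For every $\varepsilon\in(0,1)$ one can choose $\rho$ in (3.2) so that, uniformly in $t_0$ and $j$,*
$$\|T_{t_j(1-iu)}\|_{(j)}\le C(1+|u|)^{\kappa+\varepsilon},\qquad u\in\mathbb R .$$

*Proof.* Let $\Phi=T_{t_j(1-iu)}$, $l<j$ and $\|y\|_\infty\le1$. By (1.1) and Lemma 3.2,
$$D_\Phi(S_ly)\le C\min\big\{(1+|u|)^\kappa,\ (1+|u|)^{2\kappa+1}\rho^{(j-l)/2}\big\}\le C(1+|u|)^{\kappa+\varepsilon}\rho^{\theta(j-l)/2},$$
where $\theta=\varepsilon/(\kappa+1)$. Take $\rho=\sigma^{4/\theta}$. $\square$

*Proof of the maximal inequality in Theorem 0.2* i). Choose $\varepsilon<\delta-\kappa$, take $\rho$ from Lemma 3.3, and let $t_0=1$. Every $R\ge1$ can be written as $R=r/t_j$ with $r\in[1,1/\rho]$. Then $B_R^\delta=f_r(t_jA)S_j$, where
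$$f_r(\xi)=\zeta(\xi)\,(1+\xi)\,(1-\xi/r)_+^\delta ,$$
and $\zeta$ is smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$.

The only singularity of $e^\xi f_r(\xi)$ is that of $(r-\xi)_+^\delta$. Hence its Fourier transform is $O((1+|u|)^{-1-\delta})$, uniformly in $r$. By (3.3) and Lemma 3.3, Theorem 3.1 applies with
$$\Phi_{j,u}=T_{t_j(1-iu)},\qquad d\omega(u)=C(1+|u|)^{-1-\delta}\,du .\qquad\square$$

## 4. Spectral multipliers

For singular integrals we need, besides Theorem 2.2, a square function estimate which is linear in $\|x\|_1$. It comes from the concavity of the logarithm. We keep the notation (3.2).

**Lemma 4.1.** *Let $x\in L_1^+\cap\mathcal M$, and put*
$$X_j=1+S_jx,\qquad k_j=X_j^{-1/2}(X_{j+1}-X_j)X_j^{-1/2}.$$
*Then $\|k_j\|_\infty\le\rho^{-1}$ and $\sum_j\|k_j\|_2^2\le2\rho^{-3}\|x\|_1$.*

*Proof.* The resolvent identity reads $S_j=\rho S_{j+1}+(1-\rho)S_jS_{j+1}$. With $X'=S_j(X_{j+1})$ it gives
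$$X_j=\rho X_{j+1}+(1-\rho)X'.$$
Thus $0<1+k_j\le\rho^{-1}$. If $k'=X_j^{-1/2}(X'-X_j)X_j^{-1/2}$, then $\rho k_j+(1-\rho)k'=0$.

For $X\in1+(L_1^+\cap\mathcal M)$ put $L(X)=\tau(\log X)\ge0$. Suppose $X+H$ is another such operator, and let $k=X^{-1/2}HX^{-1/2}$. Then for $0\le u\le1$
$$\frac d{du}L(X+uH)=\tau\big((X+uH)^{-1}H\big)=\tau\big((1+uk)^{-1}k\big).$$
Hence $L(X+H)-L(X)=\tau(\log(1+k))$. By Taylor's formula,
$$L(X_{j+1})-L(X_j)\le\tau(k_j)-\tfrac12\rho^2\|k_j\|_2^2,\qquad L(X')-L(X_j)\le\tau(k').$$
The operator Jensen inequality gives $\log X'\ge S_j(\log X_{j+1})$, so $L(X')\ge L(X_{j+1})$. Therefore
$$L(X_{j+1})\le\rho L(X_{j+1})+(1-\rho)L(X')\le L(X_j)-\tfrac12\rho^3\|k_j\|_2^2 .$$
Sum over $j$ and use $L(X_0)\le\|x\|_1$. $\square$

*Proof of Theorem 0.2* ii). We may assume $\|m\|_{\mathcal H^s}\le1$. The projection onto $\ker A$ is a contraction for the $L_1$-norm, so we may also assume $m(0)=0$. Choose $\varepsilon<s-\kappa-\frac12$ and take $\rho$ from Lemma 3.3. Choose a nonnegative $\eta\in C_c^\infty(0,\infty)$ with $\sum_{i\in\mathbb Z}\eta(\rho^i\xi)=1$ for $\xi>0$. Given $J\in\mathbb N$, let $t_0=\rho^{-J}$ and
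$$m_J(\xi)=m(\xi)\sum_{j=0}^{2J}\eta(t_j\xi).$$

For $x\in L_2$ we have $m_J(A)x\to m(A)x$ in $L_2$, hence in measure. By homogeneity and density, the weak type inequality will follow if we prove, uniformly in $J$, that
$$\tau\big(\mathbf 1_{(2,\infty)}(|m_J(A)x|)\big)\le C\|x\|_1,\qquad x\in L_1^+\cap\mathcal M.\tag{4.1}$$

Write
$$m_J(A)=\sum_{j=0}^{2J}\Phi_j\,(S_{j+1}-S_j),$$
where
$$\Phi_j=f_j(t_jA),\qquad f_j(\xi)=m(\xi/t_j)\,\eta(\xi)\,\frac{(1+\xi)(1+\rho\xi)}{(1-\rho)\xi}.$$
The functions $e^\xi f_j(\xi)$ are bounded in $H^s$. By (3.3), Lemma 3.3 and the Cauchy–Schwarz inequality, $\|\Phi_j\|_{(j)}\le C$. The functions $f_j(t_j\,\cdot)$ are uniformly bounded and their supports have bounded overlap. So the spectral theorem gives
$$\Big\|\sum_j\Phi_j(h_j)\Big\|_2^2\le C\sum_j\|h_j\|_2^2,\qquad h_j\in L_2.\tag{4.2}$$

Apply Theorem 2.2 to $x$ with $\lambda=1$. Here $g_j$ and $b_j$ are positive. Put $x_j=S_jx$ and
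$$d_j=\mathbf 1_{(2,\infty)}(p_j^\perp x_jp_j^\perp)\le p_j^\perp .$$
Since $d_jw_j=d_j$,
$$2\tau(d_j)\le\tau(d_jx_j)=\tau\big(d_j(g_j+b_j)\big)\le\tau(d_j)+\|b_j\|_1 .$$
With the notation of Lemma 4.1, it follows that $\tau(d_jX_j)\le3\|b_j\|_1$. We now split
$$X_j^{1/2}=u_j+r_j,\qquad u_j=(p_j^\perp-d_j)X_j^{1/2},\qquad r_j=(d_j+p_j)X_j^{1/2}.$$
Then $\|u_j\|_\infty^2\le3$, and
$$\|w_j^2r_j\|_2^2=\tau(d_jX_j)+\tau(w_j^4p_j)+\tau\big(w_j^2p_j(g_j+b_j)\big)\le4\|b_j\|_1+2\tau(w_jp_j).$$
By (2.1) and Theorem 2.2,
$$\sum_j\|w_j^2r_j\|_2^2\le C\|x\|_1.\tag{4.3}$$

Since $x_{j+1}-x_j=(u_j+r_j)k_j(u_j+r_j)^*$, we have $m_J(A)x=G+B$, where
$$G=\sum_{j=0}^{2J}\Phi_j(u_jk_ju_j^*),\qquad B=\sum_{j=0}^{2J}\Phi_j\big(r_jk_ju_j^*+u_jk_jr_j^*+r_jk_jr_j^*\big).$$
By (4.2) and Lemma 4.1, $\|G\|_2^2\le C\|x\|_1$. By Theorem 2.2 iii), Hölder's inequality, (4.3) and Lemma 4.1,
$$\|p^\perp Bp^\perp\|_1\le C\sum_j\Big(\|w_j^2r_j\|_2\|k_j\|_2+\|k_j\|_\infty\|w_j^2r_j\|_2^2\Big)\le C\|x\|_1 .$$
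Finally,
$$m_J(A)x=G+p^\perp Bp^\perp+pB+p^\perp Bp ,$$
and each of the last two terms has a support projection of trace at most $\tau(p)$. Hence the left side of (4.1) is at most
$$\|G\|_2^2+\|p^\perp Bp^\perp\|_1+2\tau(p)\le C\|x\|_1 .$$
This proves the weak type inequality. The $L_p$ bounds follow by real interpolation with $L_2$ and by duality. $\square$

## 5. Individual convergence theorems

We use the following standard form of the Banach principle.

**Lemma 5.1.** *Let $(\Phi_i)$ be a net of maps which is of weak type $(1,1)$. If $\|\Phi_i(y)-y\|_\infty\to0$ for all $y$ in a dense subset of $L_1$, then $\Phi_i(x)\to x$ b.a.u. for every $x\in L_1$.*

*Proof.* Given $\varepsilon>0$, choose $y_k$ in the dense subset with $\|x-y_k\|_1\le\varepsilon4^{-k}$. There are projections $e_k$ with $\tau(e_k^\perp)\le C\varepsilon2^{-k}$ such that the compressions by $e_k$ of $x-y_k$ and of all $\Phi_i(x-y_k)$ have norm at most $2^{-k}$. Let $e=\bigwedge_{k\ge1}e_k$. Then $\tau(e^\perp)\le C\varepsilon$, and for every $k$
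$$\limsup_i\|e(\Phi_i(x)-x)e\|_\infty\le2^{1-k}.\qquad\square$$

*End of the proofs of Theorems 0.1 and 0.2.* The elements $y=T_s(y_0)$, with $s>0$ and $y_0\in L_1\cap\mathcal M$, are dense in $L_1$. By (0.IV) they satisfy $\|T_ty-y\|_\infty\to0$ as $t\to0$. So Lemma 5.1 applies to $(T_t)$.

For the Riesz means, take $f\in C_c^\infty(\mathbb R)$ with $f(0)=1$. By (3.3) and dominated convergence, $f(sA)\to\mathrm{id}$ strongly on $L_1$ as $s\to0$. Thus the elements $y=f(sA)y_0$, with $y_0\in L_1\cap\mathcal M$, are dense in $L_1$. For large $R$,
$$B_R^\delta y-y=h_R(A)y_0,\qquad h_R(\xi)=\big((1-\xi/R)^\delta-1\big)f(s\xi).$$
Since $h_R\to0$ in $C_c^\infty(\mathbb R)$, (3.3) gives $\|B_R^\delta y-y\|_\infty\to0$. $\square$

For a function $\phi$ on a discrete group $G$, let $M_\phi\lambda(g)=\phi(g)\lambda(g)$. We recall the theorem of Bożejko and Fendler [BF]: $\|M_\phi\|_{cb}\le N$ if and only if there are maps $\xi,\zeta$ from $G$ to a Hilbert space such that
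$$\phi(g^{-1}h)=\langle\zeta(g),\xi(h)\rangle,\qquad\|\xi(h)\|,\ \|\zeta(g)\|\le\sqrt N.\tag{5.1}$$

*Proof of Theorem 0.4.* By hypothesis there are finitely supported functions $\phi_n$, tending to $1$ pointwise, with $\|M_{\phi_n}\|_{cb}\le1$. We replace $\phi_n(g)$ by $\frac12\operatorname{Re}(\phi_n(g)+\phi_n(g^{-1}))$. This preserves these properties and makes $M_{\phi_n}$ an admissible map which preserves selfadjointness.

Write $\phi=\phi_n$ as in (5.1), with $N=1$. For all $h,k\in G$,
$$\|\xi(hk)-\zeta(h)\|^2\le2(1-\phi(k)).$$
Applying this with $k$ and with the identity, we see that $\sup_h\|\xi(hk)-\xi(h)\|\to0$ as $n\to\infty$. By (5.1), the multiplier with symbol $\phi_n(\cdot\,k)-\phi_n$ tends to $0$ in norm. Now
$$M_\phi(y\lambda(k))-M_\phi(y)\lambda(k)=M_{\phi(\cdot\,k)-\phi}(y)\,\lambda(k),$$
and multiplication on the left is handled by taking adjoints. Thus $D_{M_{\phi_n}}(a)\to0$, uniformly for $a$ in the unit ball of any finite dimensional subspace of the group algebra.

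Each $M_{\phi_n}$ has its range in such a subspace. We can therefore choose inductively a subsequence $S_j=M_{\phi_{n_j}}$ which is an approximate filtration with constant $1$. Theorem 3.1 and Lemma 5.1 complete the proof. $\square$

## 6. Examples

The semigroups below are well known to satisfy (0.I) and (0.II); see [JX, section 8]. In each case the trace is finite, and a w\*-dense $*$-subalgebra is spanned by eigenvectors of $A$. By Kaplansky's theorem and duality, it suffices to check (0.III) and the bound in (0.V) on this subalgebra, in the operator norm.

To check (0.III) we show that, for every $t>0$, the operator-valued function
$$F(u)=T_u\big(|T_{t-u}y|^2\big),\qquad0\le u\le t,\tag{6.1}$$
is convex. With $s+t$ in place of $t$, convexity gives
$$0\le F(s)-F(0)\le\frac s{s+t}\big(F(s+t)-F(0)\big)\le\frac st\,\|y\|_\infty^2 ,$$
which is (0.III). This convexity is the condition $\Gamma_2\ge0$. It is known in these examples (see [JM, JZ]), and we include the short verifications.

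### 6.1 Group von Neumann algebras

Let $\ell$ be a real symmetric conditionally negative definite function on a discrete group $G$, vanishing at the identity, and let $T_t\lambda(g)=e^{-t\ell(g)}\lambda(g)$. The kernel
$$(g|h)=\tfrac12\big(\ell(g)+\ell(h)-\ell(g^{-1}h)\big)$$
is positive definite. If $T_ty=\sum_gc_g\lambda(g)$, then
$$F(u)=\sum_{g,h}e^{2u(g|h)}\,\overline{c_g}\,c_h\,\lambda(g)^*\lambda(h).$$
By Schur's product theorem this is a power series in $u$ with positive coefficients. So (0.III) always holds.

Suppose now that $\ell(g)=d(o,go)$ for an isometric action of $G$ on a real tree. For $r\ge0$, the relation $(g|h)>r$ is an equivalence relation on $\{\ell>r\}$. Hence
$$\mathbf 1_{\{(g|h)>r\}}=\langle\xi_r(g),\xi_r(h)\rangle\qquad\text{with}\qquad\|\xi_r(g)\|=\mathbf 1_{\{\ell(g)>r\}} .$$
Therefore
$$e^{-z\ell(g^{-1}h)}=e^{-z\ell(g)}e^{-z\ell(h)}\Big(1+2z\int_0^\infty e^{2zr}\langle\xi_r(g),\xi_r(h)\rangle\,dr\Big).$$
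With $t=\operatorname{Re}z$, (5.1) gives
$$\|T_z\|_{cb}\le\sup_g\,e^{-2t\ell(g)}\Big(1+2|z|\int_0^{\ell(g)}e^{2tr}\,dr\Big)\le\frac{|z|}{\operatorname{Re}z}.$$
Thus (0.V) holds with $\kappa=1$.

Ozawa [Oz, Theorem 1] proved that the word length of a hyperbolic group satisfies $\|M_{w^\ell}\|_{cb}\le C|1-w|/(1-|w|)$ for $|w|<1$. From $1-e^{-z}=z\int_0^1e^{-uz}du$ we get
$$\frac{|1-e^{-z}|}{1-e^{-\operatorname{Re}z}}\le\frac{|z|}{\operatorname{Re}z}.\tag{6.2}$$
So Theorems 0.1 and 0.2 also hold, with $\kappa=1$, for every hyperbolic group whose word length is conditionally negative definite.

### 6.2 Free groups

We now prove Theorem 0.3. Part i) follows from 6.1, applied to the Cayley tree.

*Proof of* ii). Haagerup's inequality [H] says that $\|y\|_\infty\le(k+1)\|y\|_2$ if $y$ is supported on words of length $k$. Hence $T_z$ maps $L_2$ boundedly into $C_r^*(\mathbb F_n)$ for $\operatorname{Re}z>0$. So $\mu\circ T_z$ is a normal functional. Its density is $T_z\mu$, which depends holomorphically on $z$.

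Theorem 0.1 takes care of the normal part of $\mu$. By linearity, we may thus assume that $\mu$ is a state whose normal part is zero. Then $\mu$ and $\tau$ are supported by orthogonal central projections of the bidual of $C_r^*(\mathbb F_n)$.

Let $0<\varepsilon<1$. By Kaplansky's theorem there is an element $a$ of the group algebra with
$$0\le a\le1,\qquad\tau(a)+\mu(1-a)<\varepsilon .$$
Let $b=f(a)$, where $f\in C_c^\infty(\mathbb R)$, $0\le f\le1$, $f=0$ on $[0,\frac14]$ and $f=1$ on $[\frac12,1]$. Put
$$e_0=\mathbf 1_{[0,1/4]}(a),\qquad\mu'=\mu(b\,\cdot\,b),\qquad\mu''=\mu\big((1-b)\,\cdot\,(1-b)\big).$$
Then
$$\tau(e_0^\perp)\le4\varepsilon,\qquad be_0=0,\qquad\|\mu''\|\le2\varepsilon,\qquad0\le\mu\le2\mu'+2\mu''.$$

We apply Theorem 0.1 to $T_s\mu''$, and let $s\to0$ by means of Lemma 1.2. This gives a projection $e_1$ with
$$\tau(e_1^\perp)\le C\sqrt\varepsilon,\qquad e_1T_t(\mu'')e_1\le\sqrt\varepsilon\quad(t>0).$$

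Next let $H(z)=e_0T_z(\mu')e_0$. Since $a=T_1(a_0)$ for some $a_0$ in the group algebra, Lemmas 1.1 and 3.2 give, for $z\in\Sigma_1$,
$$\|H(z)\|_1=\sup_{\|y\|_\infty\le1}\big|\mu\big(b\,T_z(e_0ye_0)\,b\big)\big|\le D_{T_z}(b)\le C_a|z|^{1/2}.$$
By Cauchy's estimate, $\|H'(t)\|_1\le C_at^{-1/2}$. Therefore, for $t\le s$,
$$0\le H(t)\le h_s:=\int_0^s|H'(r)|\,dr .$$
Choose $s$ with $\|h_s\|_1\le\varepsilon$, and put $e=e_0\wedge e_1\wedge\mathbf 1_{[0,\sqrt\varepsilon]}(h_s)$. Then
$$\tau(e^\perp)\le C\sqrt\varepsilon,\qquad\limsup_{t\to0}\|e\,T_t(\mu)\,e\|_\infty\le4\sqrt\varepsilon .$$
Take the infimum of these projections along a sequence $(\varepsilon_k)$ with $\sum_k\sqrt{\varepsilon_k}$ as small as we please. This shows that $T_t\mu\to0$ b.a.u. $\square$

*Proof of* iii). It suffices to consider $n=2$. Let $Q_k$ be the projection onto the words of length $k$, and let $u_k$ be the sum of these words, normalized in $L_2$. The radial subalgebra is an $L_\infty$-space on $[0,\pi]$ for a measure comparable to $\sin^2\theta\,d\theta$. In this picture $|u_k(\theta)|\le C/\sin\theta$ and $\|u_k\|_\infty\ge ck$; see [FP, Chapter 3].

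Thus $(u_k)$ is bounded in $L_{5/2}$. Since $\|u_k\|_2=1$, it follows that $\|u_k\|_{1,\infty}\ge c$. For radial $x$ we have $Q_kx=\tau(xu_k)u_k$. Hence
$$\|Q_k\|_{L_1\to L_{1,\infty}}\ge ck .$$

On the other hand, $Q_k=m(A)$ for a smooth bump $m$ of width $1$ centered at $k$, and $\|m\|_{\mathcal H^s}\le Ck^{s-1/2}$. So a weak type bound by $C\|m\|_{\mathcal H^s}$ forces $s\ge3/2$.

For Riesz means we use the classical limitation theorem [HR]: every scalar sequence satisfies
$$|c_k|\le C_\delta\,k^\delta\,\sup_{R\ge1}\Big|\sum_{l\ge0}(1-l/R)_+^\delta\,c_l\Big|,\qquad k\ge1 .$$
Apply it to the matrix coefficients of $eQ_l(x)e$. It shows that the weak type maximal inequality for $(B_R^\delta)$ implies $\|Q_k\|_{L_1\to L_{1,\infty}}\le Ck^\delta$. This forces $\delta\ge1$. $\square$

### 6.3 Free products

Let $(\mathcal M,\tau)$ be the reduced free product of von Neumann algebras with normal faithful tracial states, and let $T_t$ multiply the reduced words of length $n$ by $e^{-nt}$. Following work of Ricard and Xu [RX], Haagerup and Möller [HM] proved that the radial multiplier $w^n$ has completely bounded norm at most $|1-w|/(1-|w|)$ for $|w|<1$. By (6.2), (0.V) holds with $\kappa=1$.

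For reduced words $a=a_1\cdots a_m$ and $b=b_1\cdots b_n$, let $\Gamma^{(l)}(a,b)$ be the part of $a^*b$ of length at most $m+n-l$. Successive cancellation gives, for $k\le\min(m,n)$,
$$\Gamma^{(2k)}(a,b)=\prod_{i\le k}\tau(a_i^*b_i)\ (a_{k+1}\cdots a_m)^*(b_{k+1}\cdots b_n).$$
Moreover, $\Gamma^{(2k+1)}(a,b)=\Gamma^{(2k)}(a,b)$ if $a_{k+1}$ and $b_{k+1}$ exist and lie in the same algebra. All remaining terms vanish. So each $\Gamma^{(l)}$ is a positive sesquilinear form. Summation by parts in (6.1) gives
$$F(u)=|T_ty|^2+\sum_{l\ge1}\big(e^{lu}-e^{(l-1)u}\big)\,\Gamma^{(l)}(T_ty,T_ty),$$
which is convex. Thus Theorems 0.1 and 0.2 apply.

### 6.4 $q$-Ornstein–Uhlenbeck semigroups

Let $|q|<1$, and let $\mathcal M=\Gamma_q(H)$ act on the $q$-Fock space $\mathcal F_q$ over the complexification of a real Hilbert space $H$ [BKS]. The map $T_t$ multiplies the Wick words of length $n$ by $e^{-nt}$.

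**Proposition 6.1.** *This semigroup satisfies* (0.III), *and* (0.V) *with $\kappa=1$. The constants depend only on $q$.*

The cancellation used for (0.V) is akin to the one behind the polynomial bounds of Avsec [A] and Wasilewski [W] for the projections onto words of a given length.

*Proof.* We have $T_u=E\pi_u$. Here $\pi_u:\Gamma_q(H)\to\Gamma_q(H\oplus H)$ is the homomorphism induced by $h\mapsto e^{-u}h\oplus(1-e^{-2u})^{1/2}h$, and $E$ is the conditional expectation onto $\Gamma_q(H\oplus0)$. Sorting Wick words by the number $k$ of letters from the second summand, we get
$$\pi_uT_{t-u}y=\sum_k(e^{2u}-1)^{k/2}\,y_k ,$$
with $y_k$ independent of $u$. Multiplication by $\Gamma_q(H\oplus0)$ preserves this number, so $E(y_k^*y_l)=0$ for $k\ne l$. Thus $F(u)=\sum_k(e^{2u}-1)^kE(|y_k|^2)$ is convex, and (0.III) holds.

We turn to (0.V). Let $N$ be the number operator, $P_0$ the vacuum projection, and $J$ the concatenation map from $\mathcal F_q\otimes\mathcal F_q$ to $\mathcal F_q$, defined on tensors of finite degree. We use two standard facts [B]. First, on tensors of any fixed bidegree,
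$$\|J\|^2\le c_q:=\prod_{i\ge1}(1-|q|^i)^{-1}.$$
Second,
$$J^*(h_1\otimes\cdots\otimes h_n)=\sum_{I\subset\{1,\dots,n\}}q^{\iota(I)}\,h_I\otimes h_{I^c},$$
where $\iota(I)$ counts the pairs $j<i$ with $i\in I$ and $j\notin I$.

On degree preserving operators, $B\star B'=J(B\otimes B')J^*$ is an associative product with unit $P_0$. Put
$$U(h_1\otimes\cdots\otimes h_l)=(-1)^lq^{l(l-1)/2}\,h_l\otimes\cdots\otimes h_1 .$$
Then $U\star1=P_0$, because in positive degree the terms indexed by $I\ni1$ and by $I\setminus\{1\}$ cancel. The equation $1\star U'=P_0$ can be solved degree by degree, and associativity forces $U'=U$.

For $|w|\le1$ let $\Theta_w=(w^NU)\star1$. Then
$$w^N\star\Theta_w=\big(w^N(1\star U)\big)\star1=1 .$$
Reversal of tensors is unitary on $\mathcal F_q$, and $\Theta_1=P_0$. Hence
$$\|\Theta_w-P_0\|\le c_q\sum_{l\ge1}|1-w^l|\,|q|^{l(l-1)/2}\le C_q|1-w| .$$

Let $c(\xi)$ denote concatenation by $\xi$ on the left, so that $J(c(\xi)\otimes1)=c(\xi)J$. A Wick word of length $n$ is a linear combination of operators $y=c(\xi)c(\xi')^*$ with $\deg\xi+\deg\xi'=n$. For such $y$ and $\zeta=e^{-z}$,
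$$J\big(\zeta^Ny\zeta^N\otimes\Theta_{\zeta^2}\big)J^*=\zeta^n\,c(\xi)\big(\zeta^{2N}\star\Theta_{\zeta^2}\big)c(\xi')^*=\zeta^ny .$$
Thus the left side equals $T_z(y)$ for every Wick polynomial $y$.

In this formula write $\Theta_{\zeta^2}=P_0+(\Theta_{\zeta^2}-P_0)$. The term $P_0$ contributes $\zeta^Ny\zeta^N$. For the other term we use $\|J(\zeta^N\otimes1)\|^2\le c_q/(1-|\zeta|^2)$, and the same bound with $\bar\zeta$. This gives
$$\|T_z\|\le1+c_qC_q\,\frac{|1-\zeta^2|}{1-|\zeta|^2}.$$
By (6.2), this is (0.V) with $\kappa=1$. $\square$
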